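\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=1.3in]{geometry}
\setlist[enumerate,1]{label={(\arabic*)}}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
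\newtheorem{remark}[thm]{Remark}

\title{Threefolds of strongly $F$-regular type have klt type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal complex threefold, not assumed to be $\bQ$-Gorenstein. We show that $X$ has klt type as soon as a dense set of its reductions to positive characteristic do. This settles, in dimension three, the conjecture that strongly $F$-regular type is equivalent to klt type, and it proves the conjecture outside codimension four in every dimension. As corollaries, klt type is a constructible condition in families of threefolds, and a projective threefold of globally $F$-regular type with $\kappa(-K_X)>0$ is of Fano type.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal variety. We say that $X$ has \emph{klt type} if locally there is a $\bQ$-divisor $\Delta\geq0$ such that $(X,\Delta)$ is klt. Over $\bC$ this says that the multiplier ideal of de Fernex and Hacon \cite{dFH09} is trivial, and McDonald \cite{McD23} showed that it is a splitting condition: $\cO_X$ is locally a summand of $\pi_*\omega_Y$ for some regular alteration $\pi\colon Y\to X$. The matching splitting condition in characteristic $p$ is strong $F$-regularity. A singularity of klt type is strongly $F$-regular modulo all large primes \cite{Tak04}. The converse is a problem of Hara and Watanabe \cite[Problem~5.3.1]{HW02}, recorded as a conjecture in \cite[Conjecture~1.1]{AA26}. Its global form is a question of Schwede and Smith \cite{SS10}.

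The difficulty is that a strongly $F$-regular reduction carries a klt boundary \cite{SS10}, but this boundary depends on $p$ and has no reason to lift. The converse is known when $X$ is $\bQ$-Gorenstein \cite{HW02}, when it is numerically $\bQ$-Gorenstein, which covers surfaces \cite{dFDTT15}, and when its anticanonical algebra is already known to be finitely generated \cite{CEMS18}. Ajit and Apsley \cite{AA26} recently proved it assuming a lower bound on the $F$-signature that is independent of $p$. In dimension three it is also known for cones over surfaces \cite{GT16,Oka17}. Our main result settles dimension three, and it needs less than $F$-regularity. Here $x_s\in X_s$ denotes the geometric fiber of a model of $x\in X$ at a closed point $s$ of a finitely generated $\bZ$-algebra.

\begin{thm}\label{main}
Let $x$ be a closed point of a normal complex threefold $X$. If $X_s$ has klt type at $x_s$ for a Zariski dense set of closed points $s$, then $X$ has klt type at $x$.
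\end{thm}

\begin{cor}\label{equiv}
For a closed point $x$ of a normal complex threefold $X$, the following are equivalent.
\begin{enumerate}
\item $X$ has klt type at $x$.
\item $X_s$ is strongly $F$-regular at $x_s$ for all $s$ in a dense open set.
\item $X_s$ is strongly $F$-regular at $x_s$ for a dense set of $s$.
\item Near $x$, the sheaf $\cO_X$ is a summand of $\pi_*\omega_Y$ for a regular alteration $\pi\colon Y\to X$.
\end{enumerate}
\end{cor}

The proof has three steps. First, complements reduce us to a log canonical pair $(X,\Theta)$ with $K_X+\Theta\sim0$. Second, on a dlt model $(Y,D)$ of one reduction we run a minimal model program directed by divisors supported on $D$, and we try to lift it to characteristic zero. Most flips lift by an explicit construction. The only steps that may fail to lift contract a curve lying on one component of $D$ and missing all the others.

The third step, which is the main new point, excludes these curves by topology. To an ample divisor $A$ supported on $D$ we attach the third Betti number $r(Y,A)$ of a punctured neighborhood of the negative part of $A$. Artin vanishing shows that this number cannot increase along the program. If one of the bad curves appears in characteristic $p$, the number drops strictly in characteristic zero, even when the curve does not lift. So we minimize $r(Y,A)$ over $\bC$ \emph{before} choosing the prime, and then the whole program lifts.

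Taking hyperplane sections gives a statement in every dimension.

\begin{cor}\label{codim}
Let $X$ be a normal complex variety such that $X_s$ is strongly $F$-regular for a dense set of $s$. Then $X$ has klt type outside a closed subset of codimension at least four.
\end{cor}

The analogous question for families in characteristic zero is studied in \cite{CLZ25,Kim25,Kim26}. For threefold singularities it follows from Theorem \ref{main}, with no uniformity hypothesis on the fibers.

\begin{cor}\label{constr}
Let $\cX\to T$ be a morphism of complex varieties whose fibers are normal threefolds. The set of $t\in T(\bC)$ such that $\cX_t$ has klt type is constructible.
\end{cor}

Schwede and Smith ask whether a projective variety of globally $F$-regular type is of Fano type. This is known for surfaces \cite{GT16,Oka17}, for Mori dream spaces \cite{GOST15}, for smooth threefolds with nef anticanonical divisor \cite{CKT24}, and under uniformity hypotheses on the reductions \cite{Kim25,AA26}. Globally $F$-regular varieties are of Fano type \cite{SS10}, so the following result applies to this question.

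\begin{thm}\label{global}
Let $X$ be a normal complex projective threefold such that $X_s$ is of Fano type for a dense set of $s$. If $h^0(X,-mK_X)\geq2$ for some $m>0$, then $X$ is of Fano type.
\end{thm}

\begin{remark}
We do not settle the local conjecture in dimension four or more, nor the global one for threefolds with $\kappa(-K_X)=0$. Apart from published results, the proof of Theorem \ref{main} uses boundedness of complements for surfaces in large characteristic, and that of Theorem \ref{global} uses it for threefolds. Both statements are recalled in Theorem \ref{jiang}.
\end{remark}

\section{Characteristic zero}

\subsection*{Preliminaries}

We follow the terminology of \cite{KM98,Kol13}. A pair $(X,\Theta)$, with $\Theta\geq0$, is \emph{Calabi--Yau} if it is log canonical and $K_X+\Theta\sim_\bQ0$. We do not require $X$ to be proper. An \emph{lc place} is a divisorial valuation of log discrepancy zero. Adding $\epsilon\div f$ to $\Theta$ subtracts $\epsilon w(f)$ from the log discrepancy of $w$, so klt type can be read off from poles of functions.

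\begin{lemma}\label{pole}
Let $(X,\Theta)$ be a Calabi--Yau pair in any characteristic, and suppose $X$ has klt type at $x$. After shrinking $X$ around $x$, there is $f\in\cO(X\setminus\Supp\Theta)$ such that $(X,\Theta+\epsilon\div f)$ is klt for $0<\epsilon\ll1$. This $f$ has a pole along every lc place. If $Y\to X$ is birational, $Y$ is normal, and all exceptional divisors are lc places, then $Y$ carries a klt Calabi--Yau boundary.
\end{lemma}
\begin{proof}
Choose a klt boundary $\Delta$ near $x$. After shrinking, $m(\Delta-\Theta)=\div f$ for some $m>0$, and $\Theta+\epsilon\div f$ is a convex combination of $\Theta$ and $\Delta$. Its crepant pullback to $Y$ is effective for small $\epsilon$, since the exceptional coefficients tend to $1$.
\end{proof}

\begin{lemma}\label{crit}
Let $(X,\Theta)$ be a complex Calabi--Yau pair and let $V=X\setminus\Supp\Theta$.
\begin{enumerate}
\item Suppose every lc place is a pole of one of $f_1,\dots,f_m\in\cO(V)$. For a general linear combination $f$ of $1,f_1,\dots,f_m$ and $0<\epsilon\ll1$, the pair $(X,\Theta+\epsilon\div f)$ is klt. In particular every lc place is a pole of $f$.
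\item Suppose $X$ is affine and $U\subseteq X$ is an open set of klt type. There are $f_1,\dots,f_m\in\cO(V)$ such that every lc place whose center meets $U$ is a pole of some $f_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take a log resolution $Y$ of $\Theta$ and of the fractional ideal $(1,f_1,\dots,f_m)$, and write the latter as $\cO_Y(\Phi)$. Then $\Phi\geq0$ contains every lc place on $Y$, and $\div_Yf=H-\Phi$ with $H$ a general member of a free linear system. The claim follows from Bertini's theorem.

For (2), cover $U$ by finitely many principal open sets $\{h\neq0\}$ on which Lemma \ref{pole} applies, and multiply each resulting function by a large power of $h$.
\end{proof}

Our flips will come from the following lemma, a simple case of Kustin--Miller unprojection.

\begin{lemma}\label{unproj}
Let $Z$ be the spectrum of a normal Cohen--Macaulay local ring, and let $E\subset Z$ be a regular prime divisor. Suppose $E$ is Cartier outside a closed set $T\subset E$ of codimension at least two in $E$. Then there is $u\in H^0(\cO_Z(E))$ that generates $\cO_Z(E)|_{E\setminus T}$. For any such $u$ and any $k\geq1$, the quotient $\cO_Z(kE)/\cO_Z((k-1)E)$ is the free $\cO_E$-module generated by $u^k$. In particular $\bigoplus_{k\geq0}\cO_Z(kE)$ is generated by the elements $1$ and $u$ of degree one.
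\end{lemma}
\begin{proof}
The line bundle $\cO_Z(E)|_{E\setminus T}$ is trivial because $E$ is regular and local. A generator lifts to $Z\setminus T$, since $H^1(Z\setminus T,\cO)=0$ by depth, and then extends to $Z$. A section of $\cO_Z(kE)$ restricts on $E\setminus T$ to $cu^k$, where $c\in\cO(E\setminus T)=\cO(E)$.
\end{proof}

A \emph{stratum} of a reduced divisor $D$ is an irreducible component of an intersection of one or more components of $D$. The last part of the next lemma is close to \cite[Theorem~4.5]{NXY19}.

\begin{lemma}\label{dlt}
Let $(Y,D)$ be a dlt threefold over an algebraically closed field of characteristic $0$ or $p>5$, with $D$ reduced and $K_Y+D$ Cartier.
\begin{enumerate}
\item $Y$ is Cohen--Macaulay with rational singularities. The lc centers are the strata, and these are normal of the expected codimension.
\item $Y$ is regular at every non-closed point of $D$. Every component of $D$ is $\bQ$-factorial, and is smooth wherever it meets another component.
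\item If all components of $D$ are $\bQ$-Cartier, then $(Y,D)$ is snc near every stratum of codimension at least two.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), see \cite[2.88 and 4.16]{Kol13}, and \cite[Theorems~3 and 19]{BK23} when $p>5$.

If $(S,\Gamma)$ is a plt surface germ with $\Gamma\neq0$ reduced, the different has coefficient $1-1/m$, and $m=1$ only when $S$ is regular \cite[3.35--3.36]{Kol13}. So $S$ is regular if $K_S+\Gamma$ is Cartier. Apply this first to $Y$ at the generic points of curves in $D$ that are not strata. Then apply it to the dlt pair obtained by adjunction on a component of $D$. Since klt surfaces are $\bQ$-factorial, this gives (2).

For (3), let $y$ lie on two components $E$ and $E'$. By (2), Lemma \ref{unproj} applies to $E$ at $y$. If $kE$ is Cartier, then $\cO_Y(kE)$ is generated at $y$ by one of $1,u,\dots,u^k$, necessarily by $u^k$. Hence $E$ is Cartier and $Y$ is smooth at $y$. The different on $E$ is reduced and the strata are normal, so $D$ is snc at $y$.
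\end{proof}

\subsection*{Results}

For the rest of this section we fix a \emph{reduced germ}. By this we mean a closed point $x$ of an affine complex log canonical threefold $(X,\Theta)$ such that $\Theta$ is reduced, $K_X+\Theta\sim0$, and $X\setminus\{x\}$ has klt type. We freely replace $X$ by an affine neighborhood of $x$.

\begin{definition}
A \emph{model} is a projective birational morphism $Y\to X$ extracting only lc places, such that the crepant pair $(Y,D=\sum D_j)$ is dlt and every $D_j$ is $\bQ$-Cartier. A \emph{polarized model} $(Y,A)$ is a model together with an ample $\bQ$-divisor $A=\sum a_jD_j$, such that every $a_j$ is nonzero and every $D_j$ with $a_j<0$ maps to $x$. For a divisor $M$ supported on $D$, we write $N(M)$ for the union of the components with negative coefficient.
\end{definition}

If $N(A)=\emptyset$ for some polarized model, then $X$ has klt type at $x$. Indeed, for a general effective $H\sim_\bQ A$, the pair $(Y,D-\epsilon A+\epsilon H)$ is klt and Calabi--Yau. Below, $\mathbf B_+$ denotes the augmented base locus.

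\begin{lemma}\label{amplemodel}
Let $Y$ be a model and let $M$ be a $\bQ$-divisor supported on $D$ such that $\mathbf B_+(M)$ contains no stratum. Let $L$ be a general $\bQ$-divisor supported on $D$. For $0<\delta\ll1$, the ample model $Y'$ of $M+\delta L$ exists and is a model, and $Y\dashrightarrow Y'$ is an isomorphism in codimension one. If $M$ is semiample and defines $Y\to Z$, then $Y'=\Proj_Z\bigoplus_k\cO_Z(\lfloor kL\rfloor)$.
\end{lemma}
\begin{proof}
For $A$ near $M$ and small $c>0$, choose an effective $H\sim_\bQ A+cD$ containing no stratum. For small $\epsilon$ the pair $(Y,(1-\epsilon c)D+\epsilon H)$ is klt, and its log canonical divisor is $\bQ$-linearly equivalent to $\epsilon A$. By \cite{BCHM10}, a neighborhood of $M$ in the span of the $D_j$ is therefore divided into finitely many rational polyhedral chambers according to the ample model. The divisor $M+\delta L$ lies in the interior of a chamber of full dimension, so every $D_j$ is $\bQ$-Cartier on $Y'$. The map $Y\dashrightarrow Y'$ is an isomorphism off $\mathbf B_+(M)$. It is thus small and an isomorphism at the generic point of every lc center, so $(Y',D)$ is dlt. The last assertion holds because $M$ is the pullback of an ample divisor on $Z$.
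\end{proof}

\begin{lemma}\label{exist}
Polarized models exist.
\end{lemma}
\begin{proof}
Apply Lemma \ref{crit}(2) with $U=X\setminus\{x\}$. Take a log resolution $\tilde Y$ of $\Theta$ and of $(1,f_1,\dots,f_m)$ that carries an ample exceptional divisor $A_0$, and write the fractional ideal as $\cO_{\tilde Y}(\Phi)$. For $c\gg0$, the ample divisor $A_0+c\Phi$ has positive coefficient at every lc place on $\tilde Y$ that does not map to $x$. The usual minimal model program turns $\tilde Y$ into a $\bQ$-factorial model $Y$ without changing the generic points of the lc centers. The pushforward $M$ of $A_0+c\Phi$ is supported on $D$, and $\mathbf B_+(M)$ contains no stratum. Now apply Lemma \ref{amplemodel}.
\end{proof}

Sheaves are now taken in the classical topology. For an open immersion $j\colon V\to Y$ and a closed set $T\subseteq Y\setminus V$, put
\[h(T)=H^3\bigl(T,(Rj_*\bQ)|_T\bigr).\]
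This group depends only on a neighborhood of $T$. It receives a restriction map from $H^3(V,\bQ)$, and there are compatible restriction maps $h(T)\to h(T')$ for $T'\subseteq T$. If $g$ is proper and an isomorphism over $V$, then $h(g^{-1}T)=h(T)$ by proper base change. For a polarized model we take $V=Y\setminus D$ and define
\[r(Y,A)=\dim h(N(A)).\]
Shrinking $X$ does not change this number.

\begin{lemma}\label{artin}
For every polarized model, the map $H^3(V,\bQ)\to h(N(A))$ is surjective.
\end{lemma}
\begin{proof}
Write $N=N(A)$. Let $\mathcal F$ be the extension by zero to $Y$ of $(Rj_*\bQ)|_{Y\setminus N}$. It suffices to show that $H^4(Y,\mathcal F)=0$.

Choose $m$ so that $mA=A_+-A_-$ is very ample, where $A_\pm$ are effective Cartier divisors without common components. Let $s_\pm$ be their local equations. In the total space of $\cO_Y(-mA)$, with fiber coordinate $\xi$, consider the closed set
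\[Y^\circ=\{\xi s_+=s_-\},\qquad \nu\colon Y^\circ\to Y.\]
The open set $Y^\circ\setminus\nu^{-1}(N)$ maps isomorphically to $V$ and misses the zero section. Let $\mathcal G$ be the extension by zero to $Y^\circ$ of its constant sheaf. Contracting the zero section is a proper morphism to an affine variety, and it embeds $V$. The derived pushforward of $\mathcal G$ is therefore a constructible sheaf with three-dimensional support on an affine variety. Artin vanishing \cite[Exp.~XIV]{SGA4} gives $H^4(Y^\circ,\mathcal G)=0$.

It remains to see that $R\nu_*\mathcal G=\mathcal F$, that is, that the stalks of $R\nu_*\mathcal G$ along $N$ vanish. This is clear away from $A_+$, where $\nu$ is an isomorphism. At a point of $N\cap\Supp A_+$ the pair is snc, by Lemma \ref{dlt}(3). On a small polydisc $U$, we may then take $s_+$ and $s_-$ to be monomials in disjoint sets of coordinates. Multiply the coordinates occurring in $s_-$ by $t\in[0,1]$, and multiply $\xi$ by $t^{\deg s_-}$. This retracts $\nu^{-1}(U)$ and $\nu^{-1}(U\cap N)$ onto the same subspace, so their relative cohomology vanishes.
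\end{proof}

This lets us compare polarized models on the two sides of a wall.

\begin{lemma}\label{compare}
Let $(Y,A)$ and $(Y',A')$ be polarized models, with small birational morphisms $g\colon Y\to Z$ and $g'\colon Y'\to Z$ to a normal variety over $X$. Suppose the exceptional locus of $g$ lies in $D$, and $g'$ is an isomorphism wherever $g$ is. Let $M$ be a $\bQ$-Cartier divisor on $Z$ supported on $g(D)$, and denote its pullbacks by $M$ as well. Assume the following.
\begin{enumerate}
\item $N(M)\subseteq N(A)$ on $Y$, and $N(M)=N(A')$ on $Y'$.
\item At each $z\in Z$ over $x$ where $g$ is not an isomorphism, the coefficients of $M$ along the components of $g(D)$ through $z$ are all positive, all negative, or all zero.
\end{enumerate}
Then the restriction $h(N(A))\to h(N(M))$ on $Y$ is surjective, and its target has dimension $r(Y',A')$.
\end{lemma}
\begin{proof}
We have $V=Z\setminus g(D)$, and this is an open subset of $V'=Y'\setminus D'$. Let $T=N(M)\subset Z$. Suppose $g$ is not an isomorphism over $z\in T$. Near $z$, the divisor $-M$ is then effective and $\bQ$-Cartier with support $g(D)=T$, so the preimage of $T$ in $Y$ or $Y'$ is the support of the pullback of $M$. It follows that $g^{-1}T=N(M)$, that $g'^{-1}T=N(A')$, and that $V'$ agrees with $V$ near $N(A')$. Hence $h(N(M))=h(T)=h(N(A'))$. The surjection of Lemma \ref{artin} for $Y'$ factors as
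\[H^3(V',\bQ)\to H^3(V,\bQ)\to h(N(A))\to h(N(M)).\qedhere\]
\end{proof}

The next statement detects a strict drop.

\begin{prop}\label{drop}
Let $(Y,A)$ be a polarized model. Let $E$ be a component of $N=N(A)$ that meets a component $P$ of $D$ not contained in $N$. Let $N'$ be the union of the other components of $N$, and let $E^\circ$ be the complement in $E$ of all other components of $D$. If there is $\gamma\in H^2_c(E^\circ,\bQ)$ with $\gamma^2\neq0$, then $h(N)\to h(N')$ is not injective.
\end{prop}
\begin{proof}
Let $\iota\colon D\to Y$ be the inclusion and let $E^*=N\setminus N'$, an open subset of the compact set $N$. The triangle $\iota^!\bQ\to\bQ_D\to\iota^*Rj_*\bQ$ gives an exact sequence
\[H^3_c(E^*,Rj_*\bQ)\xrightarrow{\ \partial\ }H^4_c(E^*,\iota^!\bQ)\longrightarrow H^4_c(E^*,\bQ)=\bQ.\]
The $\bQ$-Cartier divisors $E$ and $P$ have cycle classes, which give maps $\bQ_E\to\iota^!\bQ[2]$ and $\bQ_P\to\iota^!\bQ[2]$. Let $\zeta_1\in H^4_c(E^*,\iota^!\bQ)$ be the image of $\gamma$ under the first. Let $\zeta_2$ be the image under the second of the class of a general point in $H^2_c(P\cap E^*,\bQ)$.

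Since $P$ and $E$ meet transversally, $\zeta_2$ maps to the class of a point in $H^4_c(E^*,\bQ)$. So $\zeta_1-c\zeta_2=\partial\alpha$ for some $c\in\bQ$ and some $\alpha$. The image of $\alpha$ in $h(N)$ restricts to zero on $N'$.

To see that this image is nonzero, restrict it to $E^\circ$ and apply $\partial$. The class $\zeta_2$ dies on $E^\circ$, so we obtain the image of $\zeta_1$ in $H^4(E^\circ,\iota^!\bQ)$. Its product with $\gamma$ lies in $H^6_c(E^\circ,\iota^!\bQ)$ and maps to $\gamma^2\neq0$ in $H^6_c(Y,\bQ)=\bQ$.
\end{proof}

\section{Positive characteristic}

\subsection*{Preliminaries}

Given finitely many complex varieties, morphisms and divisors, we choose models over a finitely generated ring $\Lambda\subset\bC$. A subscript $s$ denotes the geometric fiber at a closed point of $\Spec\Lambda$. Whether a geometric property holds for a dense set of $s$ is unchanged when $\Lambda$ is enlarged. By spreading out a log resolution, we may assume that normality, the classes of singularities of given pairs, and the formation of given divisorial sheaves and their sections pass to all fibers.

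Over an algebraically closed field of characteristic $p>5$ we use the minimal model program and the base point free theorem for klt threefolds \cite{HX15,Bir16,BW17}, in the relative form of \cite[Section~2]{GNT19}. We also use Kawamata--Viehweg vanishing for Weil divisors on surfaces of del Pezzo type \cite[Theorem~1.1]{ABL22}, and the following result. The \emph{standard} coefficients are $1$ and the numbers $1-1/m$.

\begin{thm}[{\cite[Theorem~1.1]{Jia26}}]\label{jiang}
There are integers $n>0$ and $p_0>5$ with the following property. Let $(S,B)$ be a projective log canonical pair of dimension two or three over an algebraically closed field of characteristic $p>p_0$. Suppose $S$ is of Fano type, $B$ has standard coefficients, and $-(K_S+B)$ is nef. Then there is $B^+\geq B$ such that $(S,B^+)$ is log canonical and $n(K_S+B^+)\sim0$.
\end{thm}

The reference states the threefold case, and credits overlapping results to Jihao Liu. The surface case follows by applying it to $(S\times\bP^1,B\times\bP^1+S\times\{0\})$ and using adjunction; see also \cite[Corollary~3.26]{Jia25}. We need a local version, which we deduce from the surface case by the method of Prokhorov and Shokurov \cite{PS01}.

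\begin{prop}\label{localcomp}
Let $X$ be a threefold over an algebraically closed field of characteristic $p>p_0$ that has klt type at a closed point $x$. Near $x$ there is a log canonical pair $(X,\Theta)$ with $n(K_X+\Theta)\sim0$.
\end{prop}
\begin{proof}
We work over a small affine neighborhood of $x$. By \cite[Proposition~2.15]{GNT19}, there are a projective birational morphism $Y\to X$ and a $\bQ$-factorial plt pair $(Y,S+\Gamma_0)$ such that $S$ is the reduced fiber over $x$, the divisor $-S$ is nef, and $-(K_Y+S+\Gamma_0)$ is ample. Adding a general ample $\bQ$-divisor to $\Gamma_0$, we get a plt Calabi--Yau pair $(Y,S+\Gamma)$. Put
\[P=-(K_Y+S)\sim_\bQ\Gamma,\qquad M_t=(n+1)P-tS,\qquad L_j=nP-(j+1)S=K_Y+M_j.\]
For $t\geq0$ we have $S\not\subseteq\mathbf B_+(M_t)$.

The variety $Y$ is of Fano type over $X$. Run a $P$-MMP over the ample model of $-S$. On the result $Y_0$, both $-S$ and $M_t$ for $t\gg0$ are nef, and $S$ is still the whole fiber over $x$. Next run a $P$-MMP over $X$ with scaling of $-S$. This gives flips $Y_{i-1}\to Z_i\leftarrow Y_i$, each trivial for some $M_t$, and it ends with $Y_m$ on which $P$ is nef. All the pairs $(Y_i,S+\Gamma)$ and $(Z_i,S+\Gamma)$ are plt and Calabi--Yau. On each $Y_i$ the divisors $M_t|_S$ are big, so $S$ is of del Pezzo type.

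We claim that $H^1(Y_m,L_0)=0$. This rests on two observations.

(a) \emph{If $M_j$ is nef on $Y_i$, then $H^1(Y_i,L_j)\to H^1(Y_i,L_{j-1})$ is surjective.} By \cite[Lemma~5 and Theorem~19]{BK23}, the quotient $\cO(L_{j-1})/\cO(L_j)$ is $\cO_S(G)$, where
\[G=\lfloor L_{j-1}|_S\rfloor\sim_\bQ K_S+\Delta+M_j|_S,\qquad 0\leq\Delta\leq\Diff_S(0).\]
Its $H^1$ vanishes by \cite{ABL22}.

(b) \emph{If the $i$-th flip is trivial for $M_t$ with $j\leq t<j+1$, then $H^1(Y_{i-1},L_j)=H^1(Y_i,L_j)$.} Let $Y'$ be either side of the flip, and let $\mu\colon U\to Y'$ be a log resolution of $(Z_i,S+\Gamma)$. Put $L_U=\lceil K_U+(t-j)S_U+\mu^*M_t\rceil$. Over $Z_i$, this divisor is $\bQ$-linearly equivalent to $K_U+(t-j)S_U+F$ with $F$ exceptional and $\lfloor F\rfloor=0$. By Grauert--Riemenschneider vanishing over dlt threefolds \cite[Theorem~3]{BK23}, it has no higher direct images on $Y'$ or on $Z_i$. Since $(Y',(t-j)S)$ is klt, $\mu_*\cO(L_U)=\cO(L_j)$. So $H^1(Y',L_j)=H^1(Z_i,L_j)$.

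By (a), for $j\gg0$ every class in $H^1(Y_0,L_j)$ comes from $H^1(Y_0,L_{j'})$ for all $j'>j$. As $S$ is the whole fiber, the theorem on formal functions gives $H^1(Y_0,L_j)=0$. Now decrease $t$ to $0$, using (a) at the integers and (b) at the flips. This proves the claim.

On $Y_m$, Theorem \ref{jiang} gives a complement $B^+$ of $(S,\Diff_S(0))$. It corresponds to a section of $\lfloor nP|_S\rfloor$, which lifts by the claim. We obtain $B\geq0$ with $n(K_{Y_m}+S+B)\sim0$ and $\Diff_S(B)=B^+$. By inversion of adjunction \cite[Corollary~10.1]{BMP23}, this pair is log canonical near $S$. Thus $(Y_m,S+(1-\delta)B)$ is plt near $S$ for $0<\delta<1$. Its anti-log-canonical divisor $\delta P$ is nef and big over $X$, so its non-klt locus is connected near the fiber over $x$ \cite{NT20}. It is therefore plt near the whole fiber. Let $\delta\to0$ and push $S+B$ forward to $X$.
\end{proof}

\begin{lemma}\label{reduce}
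It suffices to prove Theorem \ref{main} for reduced germs.
\end{lemma}
\begin{proof}
Let $x\in X$ be a counterexample. We shrink $X$ freely.

\emph{A log canonical boundary.} Take a log resolution $Y$ with $\cO_X(-nK_X)\cdot\cO_Y=\cO_Y(-F)$, and spread it out. Applying Proposition \ref{localcomp} to one $X_s$ shows that $K_Y-F/n$ has coefficients at least $-1$ near the fiber over $x$. A general section of $\cO_X(-nK_X)$ then defines a Calabi--Yau pair $(X,\Theta)$.

\emph{The punctured neighborhood.} Let $\eta$ be the generic point of a curve through $x$. If $\eta\in\Supp\Theta$, the surface germ $X_\eta$ is numerically klt, hence klt \cite[4.11]{KM98}. Otherwise $K_X$ is $\bQ$-Cartier at $\eta$, and $X$ is klt at $\eta$ because its reductions are. So we may assume that $X\setminus\{x\}$ has klt type. Then $X_s$ has klt type everywhere for a dense set of $s$.

\emph{Removing the fractional boundary.} Let $(Y,D+B)$ be a $\bQ$-factorial dlt modification, where $D$ is the reduced part of the boundary. For small $\epsilon>0$ the pair $(Y,D+(1+\epsilon)B)$ is dlt. Let $Y_1$ be its log canonical model over $X$. The transform $B_1$ is ample and contains no lc center of the crepant pair $(Y_1,D_1+B_1)$. Hence $X_1=Y_1\setminus\Supp B_1$ is affine, and $(X_1,D_1)$ is a Calabi--Yau pair with the same lc places as $(X,\Theta)$. The varieties $X_1\setminus D_1$ and $X\setminus\Supp\Theta$ have the same prime divisors, and so the same regular functions. By Lemma \ref{crit}, $X_1$ does not have klt type. By Lemma \ref{pole}, a dense set of its reductions do.

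\emph{The index.} Let $(X_2,\Theta_2)$ be the index one cover of $(X_1,D_1)$, so that $K_{X_2}+\Theta_2\sim0$. The cover is cyclic and \'etale in codimension one. Thus $X_{2,s}$ has klt type whenever $X_{1,s}$ does and $p$ is prime to the degree \cite[2.43]{Kol13}. If $X_2$ had klt type, Lemma \ref{crit} would give a function on $X_2\setminus\Theta_2$ with a pole along every lc place. Its norm would have the same property on $X_1$, which is impossible. So $X_2$ fails to have klt type at some closed point, and the second paragraph shows that this point is a reduced germ.
\end{proof}

\subsection*{Results}

Fix a reduced germ $x\in(X,\Theta)$ satisfying the hypothesis of Theorem \ref{main}. By Lemma \ref{exist}, we can choose a polarized model for which $r(Y,A)$ takes its least value $r_0$. Only now do we spread this model out and choose a point $s$, of characteristic $p>5$, such that $X_s$ has klt type at $x_s$.

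Let $R$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. We may assume $\Lambda$ is smooth over $\bZ$. Sending \'etale coordinates at $s$ to algebraically independent lifts gives an injection $\Lambda\to R$ centered at $s$. Fix an embedding $R\subset\bC$ extending $\Lambda\subset\bC$. Let $\cX$ be the local scheme at $x_s$ of the model of $X$ over $R$. A projective $\cX$-scheme $\cY$ extends over a neighborhood of $x_s$. It therefore has a special fiber $\cY_s$ over a neighborhood of $x_s\in X_s$, and a complex fiber $\cY_\bC$ over a neighborhood of $x\in X$.

Choose a function $f$ on the special fiber as in Lemma \ref{pole}. We make no attempt to lift it.

\begin{lemma}\label{refine}
After blowing up strata of our model over $\cX$, we obtain $(\cY^1,\cD=\sum\cD_j)$ with divisors $A=\sum a_j\cD_j$ and $\Phi=\sum\phi_j\cD_j$ satisfying the following.
\begin{enumerate}
\item $A$ is ample, and $(\cY^1_\bC,A)$ is a polarized model with $r=r_0$.
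\item Every $\phi_j$ is positive, and on the special fiber $\div f=H-\Phi$, where $H\geq0$ contains no stratum.
\item The numbers $\lambda_j=-a_j/\phi_j$ are distinct.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{dlt}(3), the pair is relatively snc near the strata of codimension at least two, so blowing these up commutes with passing to fibers. On the cone of monomial valuations at the generic point of a stratum, $w\mapsto w(f)$ is the minimum of finitely many integral linear forms. A sequence of blowups of strata makes it linear on every cone \cite[Section~2]{DCP85}. Linearity means that $f$ is a monomial times a unit at the generic point of the stratum. Every component of the boundary is a pole of $f$, so this gives (2).

Pull back the original polarization and perturb it slightly to an ample divisor $A$ that has nonzero coefficients and satisfies (3). Then $N(A)$ lies in the preimage of the original negative part, and $V$ is unchanged. Lemma \ref{artin} gives $r(\cY_\bC^1,A)\leq r_0$, and equality holds by minimality.
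\end{proof}

Put $M_\lambda=A+\lambda\Phi$. Its coefficient along $\cD_j$ is $\phi_j(\lambda-\lambda_j)$.

\begin{definition}
A normal projective $\cX$-scheme $\cY$, birational to $\cY^1$, is \emph{admissible} if:
\begin{enumerate}
\item $\cY_s$ is normal, and $\cY^1\dashrightarrow\cY$ is an isomorphism in codimension one on both fibers;
\item this map is an isomorphism near the generic point of every stratum of $\cY^1_s$;
\item every $\cD_j$ is $\bQ$-Cartier on $\cY$.
\end{enumerate}
\end{definition}

Both fibers of an admissible $\cY$ are crepant to those of $\cY^1$ and snc at the generic points of their lc centers. Hence they are dlt. In particular, if $\lambda\geq0$ is not one of the $\lambda_j$ and $M_\lambda$ is ample, then $(\cY_\bC,M_\lambda)$ is a polarized model. Property (2) of Lemma \ref{refine} holds on every admissible $\cY$.

\begin{lemma}\label{wall}
Let $\cY$ be admissible with $M_\lambda$ ample, and suppose $M_{\lambda'}$ is not ample for some $\lambda'>\lambda$. There is a rational $\mu>\lambda$ such that $M_t$ is ample for $\lambda\leq t<\mu$ and $M_\mu$ defines a contraction $g\colon\cY\to\cZ$. On both fibers, $g$ is small, its exceptional locus lies in the boundary, and it is an isomorphism at the generic points of the strata. The special fiber of $\cZ$ is normal and dlt. At each closed point $z$ where $g$ is not an isomorphism, one of the following holds.
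\begin{enumerate}
\item[\textup{(I)}] Exactly one component $\cD_e$ passes through $z$, and $\mu=\lambda_e$.
\item[\textup{(II)}] Exactly two components $\cD_e$ and $\cD_{e'}$ pass through $z$, a curve in $\cD_{e,s}$ is contracted to $z$, and
\[0<\frac{\mu-\lambda_e}{\mu-\lambda_{e'}}<1.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $Y=\cY_s$ and $D_j=\cD_{j,s}$. A complete curve $C\subset Y$ with $\Phi\cdot C<0$ lies in $H\cap D$. So there are finitely many such curves, and none contains a stratum. Let $\mu$ be the first value after $\lambda$ at which $M_\mu$ has degree zero on one of them. Then $\mu$ is rational, $M_\mu$ is nef, and $M_t$ is ample on $[\lambda,\mu)$. Every $M_\mu$-trivial curve, on either fiber, is $\Phi$-negative and so lies in the boundary.

By Lemma \ref{pole}, $Y$ has a klt Calabi--Yau boundary. The base point free theorem then shows that $M_\mu$ defines a small contraction $Y\to Z$. This is an isomorphism at the generic points of the strata, so $(Z,D)$ is dlt. Both $Y$ and $Z$ have rational singularities, and hence $H^1(Y,kM_\mu)=0$ for all large and divisible $k$. Sections therefore lift to $\cY$, and they define $g\colon\cY\to\cZ$ with special fiber $Y\to Z$. The assertions about the complex fiber follow by semicontinuity.

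The point $z$ is not an lc center, so by Lemma \ref{dlt}(1) it lies on at most two components. Suppose it lies only on $D_e$, and let $C$ be a curve contracted to $z$. Then $D_e\cdot C<0$, and $M_\mu\cdot C=0$ forces $\mu=\lambda_e$.

Suppose $z$ lies on two components. The fiber over $z$ is connected, so we can name them so that some contracted curve $C\subset D_e$ meets $D_{e'}$. As $C$ is not a stratum, $b'=\phi_{e'}D_{e'}\cdot C$ is positive. Put $b=-\phi_eD_e\cdot C$. Then $\Phi\cdot C<0$ says that $b>b'$, and $M_\mu\cdot C=0$ says that $b(\mu-\lambda_e)=b'(\mu-\lambda_{e'})$. Since $\lambda_e\neq\lambda_{e'}$, we get (II).
\end{proof}

\begin{prop}\label{flip}
If only points of type \textup{(II)} occur, then $\cY^+=\Proj_\cZ\bigoplus_k\cO_\cZ(k\Phi)$ is admissible, and $M_{\mu+\delta}$ is ample on it for $0<\delta\ll1$. Over a neighborhood of each such point $z$, the special fiber of $\cD_e\subset\cY^+$ maps isomorphically to its image in $\cZ_s$.
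\end{prop}
\begin{proof}
Near a closed point where $g$ is an isomorphism there is nothing to prove, so we localize at $z$. Let $\cE\subset\cZ$ be the image of $\cD_e$, and let $E\subset Z=\cZ_s$ be its reduced special fiber. By Lemma \ref{dlt}, $Z$ is Cohen--Macaulay, $E$ is regular, and $Z$ is regular along $E\setminus\{z\}$. Hence $\cZ$ is Cohen--Macaulay and is regular along $E\setminus\{z\}$. The special fiber of $\cE$ is generically reduced with normal reduction, so it is reduced by Hironaka's lemma \cite[5.12.8]{EGA}. Thus $\cE$ is regular.

The locus where $\cE$ is not Cartier meets $Z$ only at $z$, so it has codimension at least two in $\cE$. Let $u\in H^0(\cO_\cZ(\cE))$ be as in Lemma \ref{unproj}. Its restriction to $Z$ satisfies the same condition for $E\subset Z$. Therefore both algebras
\[\bigoplus_k\cO_\cZ(k\cE)\qquad\text{and}\qquad\bigoplus_k\cO_Z(kE)\]
are generated by $1$ and $u$, and the second is the reduction of the first modulo $p$. So the $\Proj$ of the first is a small modification of $\cZ$ on which $\cE$ is ample, and its special fiber is a normal small modification of $Z$ \cite[6.2]{KM98}. In that fiber, the transform of $E$ is $\Proj\cO_E[u]=E$.

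Finally, $M_\mu$ is $\bQ$-Cartier on $\cZ$, and near $z$ we have
\[\Phi-\frac{1}{\mu-\lambda_{e'}}M_\mu=\phi_e\Bigl(1-\frac{\mu-\lambda_e}{\mu-\lambda_{e'}}\Bigr)\cE.\]
The right side is a positive multiple of $\cE$. So the modification just constructed is $\cY^+$, both components are $\bQ$-Cartier on it, and $\Phi$ is ample over $\cZ$.
\end{proof}

Points of type (I) are excluded by our choice of $r_0$.

\begin{prop}\label{notypeI}
In Lemma \ref{wall}, suppose $\lambda\geq0$ and $r(\cY_\bC,M_t)=r_0$ for $t$ slightly smaller than $\mu$. Then no point of type \textup{(I)} occurs.
\end{prop}
\begin{proof}
Suppose one occurs, and put $\cE=\cD_e\subset\cY$. Since $\lambda_e=\mu>0$, we have $a_e<0$. So $\cE$ lies over the section $x$ and is proper over $R$. Let $\cB\subset\cE$ be its intersection with the other components.

The divisor $M_\mu$ is big on $\cE_s$ and has coefficient zero along $\cE$. Hence $\cE_s$ meets a component on which $M_\mu$ has positive coefficient. Strata lift, so the same holds for $\cE_\bC$.

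There is a contracted curve $C\subset\cE_s$ disjoint from $\cB_s$. It is $\bQ$-Cartier on the reduced surface $\cE_s$, and $C^2<0$. For $\ell\neq p$ it therefore defines a class of nonzero square in the relative cohomology $H^2(\cE_s,\cB_s;\bQ_\ell)$. Proper base change gives a ring homomorphism
\[H^*(\cE_s,\cB_s;\bQ_\ell)\cong H^*(\cE,\cB;\bQ_\ell)\longrightarrow H^*(\cE_\bC,\cB_\bC;\bQ_\ell).\]
In degree four both sides are spanned by the square of an ample class, so the map is an isomorphism there. Hence the cup product on $H^2_c(\cE_\bC\setminus\cB_\bC,\bQ)$ is nonzero. By Proposition \ref{drop}, the map $h(N(M_t))\to h(N(M_\mu))$ on $\cY_\bC$ is not injective.

Apply Lemma \ref{amplemodel} to $\cY_\bC$ and $M_\mu$, with $L$ having positive coefficient along $\cE_\bC$. This gives a polarized model $(Y',A')$ over $\cZ_\bC$ with $N(A')=N(M_\mu)$. Any point of $\cZ_\bC$ over $x$ where $g$ is not an isomorphism specializes to a point of type (I) or (II). So condition (2) of Lemma \ref{compare} holds, and that lemma gives $r(Y',A')<r_0$. This contradicts minimality.
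\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduce} we may use the setup above. Start from $\cY^1$ and $\lambda=0$, and increase $\lambda$. We maintain an admissible $\cY$ on which $M_\lambda$ is ample, with $r(\cY_\bC,M_\lambda)=r_0$ whenever $\lambda$ is not one of the $\lambda_j$.

If we pass some $\lambda_j$ while $M_\lambda$ stays ample, then $r$ does not increase, by Lemma \ref{compare} with $g$ and $g'$ the identity. If we reach a value $\mu$ as in Lemma \ref{wall}, then only points of type (II) occur, by Proposition \ref{notypeI}. We replace $\cY$ by the flip of Proposition \ref{flip}. Lemma \ref{compare}, with $M=M_\mu$, again shows that $r$ does not increase. In both cases $r$ remains equal to $r_0$ by minimality.

We claim that only finitely many flips occur before $\lambda$ exceeds all the $\lambda_j$. The argument is a form of special termination. If the claim fails, infinitely many consecutive flips occur in an open interval $I$ containing no $\lambda_j$. Order the components by increasing distance of $\lambda_j$ from a fixed point of $I$. By (II), $e$ always precedes $e'$. Let $\rho_j$ be the dimension of the space of numerical classes of complete curves over $x_s$ on the surface $\cD_{j,s}$. For a given flip, consider the first component that plays the role of $\cD_e$ at some point $z$. It does not play the role of $\cD_{e'}$ at any point, and no earlier component is modified. By Proposition \ref{flip}, the flip contracts a curve on this component and extracts none. So $(\rho_j)$ decreases lexicographically, which cannot happen infinitely often.

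We thus reach $\lambda>\max_j\lambda_j$ with $M_\lambda$ ample. The polarized model $(\cY_\bC,M_\lambda)$ has $N(M_\lambda)=\emptyset$, so $X$ has klt type at $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
The equivalence of (1) and (4) is the main result of \cite{McD23}. The implication (1)$\implies$(2) follows from \cite{Tak04}, and (2)$\implies$(3) is trivial. A strongly $F$-regular singularity has klt type \cite{SS10,HW02}, so (3)$\implies$(1) by Theorem \ref{main}.
\end{proof}

In the next two proofs we identify the algebraic closure of a complex function field with $\bC$ as an abstract field.

\begin{proof}[Proof of Corollary \ref{codim}]
We may assume $X$ is affine. If $\dim X\leq3$, apply Corollary \ref{equiv} to the product of $X$ with an affine space. If $\dim X>3$, let $X'$ be the geometric generic hyperplane section. General hyperplane sections of a strongly $F$-regular variety are strongly $F$-regular \cite[Theorem~6.1]{SZ13}, so $X'$ satisfies the hypothesis. The map $X'\to X$ is a composition of a smooth morphism, a localization and an extension of the ground field. The multiplier ideal of \cite{dFH09} commutes with all three. A component of its zero locus of codimension at most three in $X$ would thus give one in $X'$. We conclude by induction on the dimension.
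\end{proof}

\begin{proof}[Proof of Corollary \ref{constr}]
If the geometric generic fiber has klt type, then so do the fibers over a dense open set, by spreading out boundaries and log resolutions. Conversely, suppose a dense set of fibers have klt type, and choose a model $T_\Lambda$ of $T$. Each of these fibers defines a point of $T_\Lambda$. By spreading out again, a dense set of closed points in the closure of that point have fibers of klt type. All these closed points together are dense in $T_\Lambda$, so the geometric generic fiber has klt type by Theorem \ref{main}. Noetherian induction finishes the proof.
\end{proof}

\section{Projective threefolds}

We now prove Theorem \ref{global}. Let $X$ be as in its statement.

\subsection*{Preliminaries}

Take a small $\bQ$-factorialization of a reduction $X_s$ of Fano type, and run an anticanonical minimal model program. Theorem \ref{jiang} applies to the result, and the complement pulls back to one on $X_s$. Argue as at the start of Lemma \ref{reduce}, using the base ideal of $|-nK_X|$. This gives a Calabi--Yau pair $(X,\Theta)$ over $\bC$. Put $V=X\setminus\Supp\Theta$.

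\begin{lemma}\label{big}
The fraction field of $\cO(V)$ is $\bC(X)$.
\end{lemma}
\begin{proof}
By hypothesis $V$ carries a nonconstant regular function. Choose an snc compactification $(U,\Delta)$ of the smooth locus of $V$ on which this function defines a morphism $U\to\bP^1$. The fiber at infinity is supported on $\Delta$. For a dense set of $s$ the divisor $\Theta_s$ is big, so $\Delta_s$ is big, and so is its restriction to a general fiber.

An effective divisor on a smooth projective surface is big exactly when the intersection matrix of its components is not negative semidefinite. This matrix is generically constant in families. So $\Delta$ is big on the general fiber of $U\to\bP^1$. As $\Delta$ also supports a fiber, it is big, and the lemma follows.
\end{proof}

Consider projective Calabi--Yau pairs $(Y,\Delta)$ crepant birational to $(X,\Theta)$, such that every divisor on $Y$ that is exceptional over $X$ is an lc place. Put $V_Y=Y\setminus\Supp\Delta$, so that $\cO(V)\subseteq\cO(V_Y)$. The convex combination used in Lemma \ref{pole} shows that $Y_s$ has klt type whenever $X_s$ is of Fano type. Call a prime divisor $G\subset V_Y$ \emph{collapsed} if the restrictions to $G$ of the functions in $\cO(V_Y)$ have transcendence degree less than two. By Lemma \ref{big}, there are finitely many collapsed divisors.

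\subsection*{Results}

\begin{prop}\label{globalpole}
For every such $(Y,\Delta)$, some $f\in\cO(V_Y)$ has a pole along every lc place.
\end{prop}
\begin{proof}
Choose finitely many functions in $\cO(V_Y)$, including $1$, that generate $\bC(X)$ and have transcendence degree two on every divisor of $V_Y$ that is not collapsed. Let $f_0$ be a general linear combination of them. Resolve this linear system and pass to a $\bQ$-factorial dlt model over $Y$, as in Lemma \ref{exist}. This changes neither $\cO(V_Y)$ nor the divisors of $V_Y$. So we may assume that $(Y,\Delta)$ is $\bQ$-factorial and dlt, and that $\div f_0=H-\Phi$, where $\Phi\geq0$ is big and supported on $\Delta$, and $H\geq0$ contains no lc center.

Let $B$ be the fractional part of $\Delta$, and let $Y_1$ be the log canonical model of $(Y,\Delta+\epsilon(B+H))$. It is the ample model of $B+\Phi$, so $W=Y_1\setminus\Supp(B_1+\Phi_1)$ is affine. We record three properties of $W$.

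First, the pullback of $B_1+\Phi_1$ is at most that of $B+\Phi$. So every divisor of $V_Y$ has a center on $W$, and $\cO(W)\subseteq\cO(V_Y)$. The chosen functions are regular on $W$. Hence the divisors of $V_Y$ contracted on $Y_1$ are exactly the collapsed ones.

Second, no lc center of $(Y_1,\Delta_1)$ lies in $\Supp(B_1+H_1)$. So $f_0$ has a pole along every lc place whose center misses $W$.

Third, $W$ has klt type by Theorem \ref{main}. By Lemma \ref{crit}, some function on $W\setminus\Supp\Delta_1$ has a pole along every remaining lc place.

We now use induction on the number of collapsed divisors. If there are none, the function just found lies in $\cO(V_Y)$, and we conclude by Lemma \ref{crit}(1).

Otherwise, let $G$ be a collapsed divisor. The collapsed divisors have log discrepancy one, so there is a dlt modification $Y'\to Y_1$ extracting all of them except $G$, and otherwise only lc places. The divisors of $V_{Y'}$ are those of $V_Y$ other than $G$. By induction, some $f\in\cO(V_{Y'})$ has a pole along every lc place. It suffices to show that $\ord_Gf\geq0$.

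Suppose $\ord_Gf<0$. Choose a nonzero $f'\in\cO(W)$ vanishing on the center of $G$, so that $\ord_Gf'>0$. Write two rational functions with algebraically independent restrictions to $G$ as $b_i/c_i$, with $b_i,c_i\in\cO(V_Y)$. For sufficiently divisible $k$, we can multiply $b_i^k$ and $c_i^k$ by a common monomial in $f$ and $f'$ so that both have order zero along $G$. These products lie in $\cO(V_Y)$, and their ratios are the functions $(b_i/c_i)^k$. This contradicts the assumption that $G$ is collapsed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Apply Proposition \ref{globalpole} to $(X,\Theta)$. By Lemma \ref{crit}(1), $X$ has a klt Calabi--Yau boundary that is $\bQ$-linearly equivalent to $\Theta$. This boundary is big by Lemma \ref{big}. Hence a small $\bQ$-factorialization of $X$ is of Fano type, and so is $X$.
\end{proof}

\begin{thebibliography}{dFDTT15}

\bibitem[AA26]{AA26} R.~Ajit and D.~Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.

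\bibitem[ABL22]{ABL22} E.~Arvidsson, F.~Bernasconi, and J.~Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. \textbf{158} (2022).

\bibitem[BK23]{BK23} F.~Bernasconi and J.~Koll\'ar, \emph{Vanishing theorems for threefolds in characteristic $p>5$}, Int. Math. Res. Not. (2023); arXiv:2012.08343.

\bibitem[BMP$^+$23]{BMP23} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023).

\bibitem[Bir16]{Bir16} C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

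\bibitem[BW17]{BW17} C.~Birkar and J.~Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. \textbf{313} (2017).

\bibitem[CKT24]{CKT24} P.~Cascini, T.~Kawakami, and S.~Takagi, \emph{Threefolds of globally $F$-regular type with nef anti-canonical divisor}, arXiv:2410.03871.

\bibitem[CEMS18]{CEMS18} A.~Chiecchio, F.~Enescu, L.~E. Miller, and K.~Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu \textbf{17} (2018).

\bibitem[CLZ25]{CLZ25} S.~R. Choi, Z.~Li, and C.~Zhou, \emph{Variation of cones of divisors in a family of varieties -- Fano type case}, arXiv:2504.04109.

\bibitem[DCP85]{DCP85} C.~De~Concini and C.~Procesi, \emph{Complete symmetric varieties II: intersection theory}, Adv. Stud. Pure Math. \textbf{6} (1985).

\bibitem[dFDTT15]{dFDTT15} T.~de~Fernex, R.~Docampo, S.~Takagi, and K.~Tucker, \emph{Comparing multiplier ideals to test ideals on numerically $\bQ$-Gorenstein varieties}, Bull. Lond. Math. Soc. \textbf{47} (2015).

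\bibitem[dFH09]{dFH09} T.~de~Fernex and C.~D. Hacon, \emph{Singularities on normal varieties}, Compos. Math. \textbf{145} (2009).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES \textbf{24} (1965).

\bibitem[GNT19]{GNT19} Y.~Gongyo, Y.~Nakamura, and H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[GOST15]{GOST15} Y.~Gongyo, S.~Okawa, A.~Sannai, and S.~Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[GT16]{GT16} Y.~Gongyo and S.~Takagi, \emph{Surfaces of globally $F$-regular and $F$-split type}, Math. Ann. \textbf{364} (2016).

\bibitem[HX15]{HX15} C.~D. Hacon and C.~Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. \textbf{28} (2015).

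\bibitem[HW02]{HW02} N.~Hara and K.-i. Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[Jia25]{Jia25} X.~Jiang, \emph{Boundedness of complements for fibered Fano threefolds in positive characteristic}, arXiv:2506.00553.

\bibitem[Jia26]{Jia26} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[Kim25]{Kim25} D.~Kim, \emph{On volumes and the generic invariance of Fano type varieties}, arXiv:2506.13603.

\bibitem[Kim26]{Kim26} D.~Kim, \emph{On constructibility of klt type varieties and simple $D$-module}, arXiv:2610.08334.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, 1998.

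\bibitem[McD23]{McD23} P.~M. McDonald, \emph{Multiplier ideals and klt singularities via (derived) splittings}, arXiv preprint, 2023.

\bibitem[NT20]{NT20} Y.~Nakamura and H.~Tanaka, \emph{A Witt Nadel vanishing theorem for threefolds}, Compos. Math. \textbf{156} (2020).

\bibitem[NXY19]{NXY19} J.~Nicaise, C.~Xu, and T.~Y. Yu, \emph{The non-archimedean SYZ fibration}, Compos. Math. \textbf{155} (2019).

\bibitem[Oka17]{Oka17} S.~Okawa, \emph{Surfaces of globally $F$-regular type are of Fano type}, Tohoku Math. J. \textbf{69} (2017).

\bibitem[PS01]{PS01} Yu.~G. Prokhorov and V.~V. Shokurov, \emph{The first main theorem on complements: from global to local}, Izv. Math. \textbf{65} (2001).

\bibitem[SS10]{SS10} K.~Schwede and K.~E. Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010).

\bibitem[SZ13]{SZ13} K.~Schwede and W.~Zhang, \emph{Bertini theorems for $F$-singularities}, Proc. Lond. Math. Soc. \textbf{107} (2013).

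\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, tome 3}, Lecture Notes in Math. 305, 1973.

\bibitem[Tak04]{Tak04} S.~Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. \textbf{13} (2004).

\end{thebibliography}

\end{document}
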